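\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\def\RR{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\phi{\varphi}
\def\uu{\underline u}
\def\one{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\sc A mountain pass theorem with regular free boundary for the
Bernoulli problem arising in the theory of ideal fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\sc Abstract}.
We consider the free boundary problem $\Delta u=0$ in $\{u>0\}$,
$|\nabla u|=\lambda$ on $\Omega\cap\partial\{u>0\}$, in a bounded domain
$\Omega\subset\RR^N$, $N\geq2$. We show that every mountain pass level of the
Alt--Caffarelli functional is attained by a solution whose free boundary,
outside a closed set of dimension at most $N-7$, consists locally of one smooth
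hypersurface or of two tangent ones. This solution is stable or else minimizes
the energy near every point. We deduce that the interior Bernoulli problem in any
smooth bounded domain has two ordered nontrivial solutions for every $\lambda$
above the Bernoulli constant. Both are classical if $\Omega$ is mean convex and
$N\leq6$. The proof uses a truncation at a minimizer, a min-max argument for the
discontinuous functional itself, and a compactness theorem for stable solutions.\\
{\bf 2020 Mathematics Subject Classification:} 35R35, 49J35, 35B65, 35J20, 58E05.\\
{\bf Key words:} one-phase Bernoulli problem, mountain pass, regularity of the
free boundary, stable solution, multiplicity.}

\section{Introduction and preliminary results}

When an ideal fluid circulates steadily around a cavity, the pressure is constant
on the wall of the cavity, and by Bernoulli's law so is the speed. The position of
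the wall is unknown. The same condition appears in the design of condensers and
insulating layers, see \cite{FR}. After normalizing the speed, one arrives at
\begin{equation}\label{B}
\left\{\begin{array}{ll}
u\geq0 &\mbox{in }\Omega,\\
\Delta u=0 &\mbox{in }\{u>0\},\\
|\nabla u|=1 &\mbox{on }\Omega\cap\partial\{u>0\}.
\end{array}\right.
\end{equation}
This is the Euler--Lagrange equation of the functional
$$J(u)=D(u)+|\{u>0\}|,\qquad D(u)=\int_\Omega|\nabla u|^2\,dx .$$

Minimizers of $J$ are well understood. Their study began with Alt and Caffarelli
\cite{AC}. By \cite{W,CJK,JS} and the recent preprint \cite{O}, their free
boundaries are smooth outside a set of dimension at most $N-7$, and this bound is
optimal \cite{DJ}. Stable solutions have been studied more recently. Entire
classical stable solutions are one-dimensional in $\RR^3$ \cite{CFFS}, in $\RR^4$
\cite{FS}, and in $\RR^5$ and $\RR^6$ \cite{LZ}. A survey is given in \cite{F}.

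Much less is known about saddle points, although they occur already in a ball with
constant boundary data. Since $J$ is discontinuous, the usual procedure is to
smooth it, apply the Mountain Pass Theorem and pass to the limit. Jerison and
Perera \cite{JP} did so for a related functional from plasma physics. They obtained
a smooth free boundary in the plane, but only partial regularity for $N\geq3$.
Liu, Wang and Wei \cite{LWW} constructed smooth solutions of \eqref{B} by a mountain
pass under axial symmetry. For general critical points, Kriventsov and Weiss
\cite{KW} proved rectifiability of the free boundary. The problem addressed here is
whether a mountain pass of $J$ always yields a solution with a smooth free
boundary, up to a singular set as small as that of a minimizer.

We now fix the terminology and list the known facts to be used. Let $U\subset\RR^N$
be open, $N\geq2$, and write $P=\{u>0\}$. A continuous function $u\geq0$ is a
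{\it classical solution} in $U$ if $P$ is, near each point of $U\cap\partial P$,
one side of a smooth hypersurface, $u|_P$ is smooth up to this hypersurface, and
\eqref{B} holds in $U$. The function $0$ is allowed.

A point is {\it regular} for $u$ if near it $u=u^1+u^2$, where $u^1,u^2$ are
classical solutions with disjoint positivity sets. Their free boundaries are called
{\it sheets}, and a point lying on both is a {\it double point}. For instance,
$|x_N|$ has a hyperplane of double points. The points which are not regular form a
relatively closed set $\Sigma(u)$. We write $\dim$ for Hausdorff dimension, and a
set of negative dimension is empty.

A {\it solution} in $U$ is a locally Lipschitz function $u\geq0$, harmonic in $P$,
such that $\Sigma(u)$ is polar, that is, has zero $H^1$-capacity. Sets of locally
finite $\HH^{N-2}$ measure are polar. A closed polar set $Z$ is $\HH^{N-1}$-null,
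does not disconnect a domain, and may be ignored in the maximum principle for
bounded subharmonic functions. Moreover, every $\eta\in C_c^1(U)$ is the limit, in
$H^1$ and boundedly pointwise off $Z$, of functions in $C^1_c(U\setminus Z)$. We
call this approximation {\it cutting off} $Z$.

Let $u$ be a solution. We denote by $\Gamma$ its free boundary outside $\Sigma(u)$,
each sheet being counted separately, and by $\nu=\nabla u$ the inner normal of a
sheet. By the divergence theorem, after cutting off $\Sigma(u)$,
\begin{gather}
\int_\Gamma\zeta\,d\HH^{N-1}=-\int_P\nabla u\cdot\nabla\zeta\,dx,
\qquad\zeta\in C_c^1(U),\label{lap}\\
\int_U\big[(|\nabla u|^2+\chi)\,{\rm div}\,\xi-2\nabla u\cdot D\xi\,\nabla u\big]dx=0,
\qquad\xi\in C_c^1(U,\RR^N),\label{stat}
\end{gather}
with $\chi=\one_P$. Note that two functions $\chi$ satisfying \eqref{stat} with the
same $u$ differ by a locally constant function. Any locally Lipschitz $u\geq0$
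which is harmonic in $P$ satisfies
\begin{equation}\label{en}
\int_U|\nabla u|^2\zeta\,dx=-\int_Uu\,\nabla u\cdot\nabla\zeta\,dx,
\qquad\zeta\in C_c^1(U),
\end{equation}
as one sees by testing with $(u-t)_+\zeta$ and letting $t\to0$.

At a double point we can choose coordinates in which the two positivity sets are
$\{x_N>f_1(x')\}$ and $\{x_N<f_2(x')\}$, where $f_1\geq f_2$ both vanish to first
order at $0$. There $u^1_{\nu\nu}=\Delta f_1$ and $u^2_{\nu\nu}=-\Delta f_2$. Hence
\begin{equation}\label{dbl}
u^1_{\nu\nu}+u^2_{\nu\nu}\geq0\quad\mbox{at every double point.}
\end{equation}

A solution is {\it stable} in $U$ if, for some relatively closed polar set
$Z\supset\Sigma(u)$,
\begin{equation}\label{stab}
\int_P|\nabla\phi|^2\,dx+\int_\Gamma u_{\nu\nu}\,\phi^2\,d\HH^{N-1}\geq0
\end{equation}
for all $\phi=\Psi(x,\nabla u(x))$ with $\Psi\in C_c^1((U\setminus Z)\times\RR^N)$.
The dependence on $\nabla u$ only serves to let $\phi$ take different values on two
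sheets at a double point.

Let $J_B$ denote the energy in a ball $B$. We say that $u$ {\it minimizes near} $x$
if $J_B(u)\leq J_B(w)$ for some ball $B\ni x$ and all $w\in u+H^1_0(B)$. A
{\it blow-up} of $u$ at a zero $x$ is a locally uniform limit of
$u(x+r_j\,\cdot)/r_j$ with $r_j\to0$.

\smallskip
\noindent(R1) \cite{AC,KN,W,CJK} If $u\geq0$ minimizes near every point of $U$, then
$u$ is a solution without double points. If in addition it minimizes with respect to
$L^2$-small perturbations compactly supported in $U$, then it is stable in $U$.
A minimizer in all balls of $\RR^N$ with $u(0)=0$ satisfies $u(x)\leq C_N|x|$.

\smallskip
\noindent(R2) \cite{DT} Let $u\geq0$ satisfy $J_B(u)\leq(1+Cr)J_B(w)$ for all balls
$B\Subset U$ of small radius $r$ and all nonnegative $w\in u+H_0^1(B)$. Then $u$ is
locally Lipschitz, and its blow-ups minimize in all balls of $\RR^N$.

\smallskip
\noindent(R3) \cite[Theorem 8.1]{AC}, \cite{KN} There is $\tau_0=\tau_0(N)\in(0,1/2)$
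with the following property. Let $u\geq0$ be Lipschitz in $B_{1/2}$, with
$\Delta u=\HH^{N-1}|_{\partial P}$ and $|\nabla u-e|\leq\tau_0$ in $P$ for a unit
vector $e$. Then $u$ is classical in $B_{1/4}$, its free boundary there is a graph
in the direction $e$, and the derivatives of each order of this graph and of $u|_P$
obey universal bounds. (The gradient condition makes $\partial P$ a Lipschitz graph
with small constant, from which $u$ grows linearly. So $u$ is a flat weak solution
in the sense of \cite{AC}.)

\smallskip
\noindent(R4) \cite{W} Let $u\geq0$ be Lipschitz and harmonic in $P$, and let
\eqref{stat} hold with some bounded $\chi$. Then the blow-ups of $u$ are
$1$-homogeneous. Indeed, \eqref{stat} and \eqref{en} give Weiss's formula
$$\frac{d}{dr}\Big(r^{-N}\!\int_{B_r}(|\nabla u|^2+\chi)-r^{-N-1}\!\int_{\partial B_r}u^2\Big)
=2r^{-N-2}\!\int_{\partial B_r}(x\cdot\nabla u-u)^2 .$$

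\noindent(R5) \cite{CJK,JS,O}, see \cite[Theorem 3]{F}. Let $2\leq d\leq6$. A nonzero
$1$-homogeneous classical solution in $\RR^d\setminus\{0\}$ which satisfies
\eqref{stab} for all $\phi\in C_c^1(\RR^d\setminus\{0\})$ equals $(e\cdot x)_+$ for
a unit vector $e$.

\smallskip
The cases $d=5,6$ of (R5) come from the preprint \cite{O}, which is used nowhere
else. Without it, everything below holds with $N-5$ in place of $N-7$ and with
$N\leq4$ in place of $N\leq6$.

\section{The main results}

We work under the following hypotheses.

\smallskip
\noindent(H1) $\Omega\subset\RR^N$ is a bounded Lipschitz domain and
$g\in H^1(\Omega)\setminus H_0^1(\Omega)$ is nonnegative. We set
$E=\{w\in g+H^1_0(\Omega);\ w\geq0\}$, with the $H^1$ topology.

\smallskip
\noindent(H2) The functions $w_0,w_1\in E$ are bounded by a constant $M$, and
$$c:=\inf_\gamma\,\sup_{t\in[0,1]}J(\gamma(t))>\max\{J(w_0),J(w_1)\},$$
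where $\gamma$ runs over the continuous paths in $E$ from $w_0$ to $w_1$.

\medskip
\noindent{\bf Example.} The inequality in (H2) holds if $w_0$ is a strict local
minimizer for the $L^2$ distance, $w_1\neq w_0$ and $J(w_1)\leq J(w_0)$. Indeed, $J$
attains its minimum on each small $L^2$-sphere about $w_0$.

\medskip
Let $\uu$ be any minimizer of $J$ on $\{w\in E;\ w\leq\min\{w_0,w_1\}\}$. It exists
by the direct method.

\begin{teo}\label{t1}
Under {\rm(H1)} and {\rm(H2)}, problem \eqref{B} has a solution $u\in E$ with
$$J(u)=c,\qquad\uu\leq u\leq M,\qquad\dim\Sigma(u)\leq N-7 .$$
It has at least one of the following properties:

{\rm(a)} $u$ minimizes near every point of $\Omega$, and so has no double points;

{\rm(b)} $u$ is stable in $\Omega$.

\noindent Moreover, $u$ is stable in at least one of any two disjoint open subsets
of $\Omega$.
\end{teo}

We apply this to the interior Bernoulli problem
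\begin{equation}\label{IB}
\left\{\begin{array}{ll}
\Delta u=0 &\mbox{in }\{u>0\},\\
|\nabla u|=\lambda &\mbox{on }\Omega\cap\partial\{u>0\},\\
u=1&\mbox{on }\partial\Omega .
\end{array}\right.
\end{equation}
A solution of \eqref{IB} is a function $u\in C(\overline\Omega)$, equal to $1$ on
$\partial\Omega$, such that $u/\lambda$ is a solution in $\Omega$ in the above sense.
Singular and double points of $u$ are those of $u/\lambda$. We call $u$
{\it nontrivial} if $u\not\equiv1$.

\begin{teo}\label{t2}
Let $\Omega\subset\RR^N$ be a smooth bounded domain. There is $\lambda^\star>0$ such
that \eqref{IB} has no nontrivial solution for $0<\lambda<\lambda^\star$, and has two
distinct nontrivial solutions $u_1\leq u_2$, with singular sets of dimension at most
$N-7$, for every $\lambda>\lambda^\star$. If $\partial\Omega$ has nonnegative mean
curvature, they have no double points. If moreover $N\leq6$, both are classical.
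\end{teo}

\noindent{\bf Remark.} Solutions like $u_1$ have long been obtained by minimization
or by sub- and supersolutions \cite{AC,FR,CT}. The new object is $u_2$. As explained
by Henrot and Onodera \cite{HO}, those methods do not reach the saddle points of
\eqref{IB}, and in the volume-constrained method of Flucher and Rumpf \cite{FR} the
number $\lambda$ is a Lagrange multiplier which cannot be prescribed. The result of
\cite{HO} continues a given nondegenerate solution over a short interval of
$\lambda$. Theorem \ref{t2} covers all smooth domains and all $\lambda>\lambda^\star$.
We do not prove that the solutions $u_2$ form the shrinking family conjectured in
\cite{FR}. Nor do we exclude double points in case (b) of Theorem \ref{t1}. They
correspond to the touching points allowed in the min-max theory of constant mean
curvature hypersurfaces \cite{ZZ}.

\smallskip
The plan of the proof comes from Mih\u ailescu and R\u adulescu \cite{MR}, who built
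on Perera \cite{P1} to treat an equation of $p(x)$-Laplace type. They find one
solution by minimization, truncate the problem at it, separate it from the trivial
solution by a small measure argument, and obtain an ordered second solution by a
mountain pass. Perera \cite{P2} used a similar plan for weak solutions of a problem
of Prandtl--Batchelor type. Here the truncation has a further use: it prevents a loss
of energy at $\partial\Omega$ (Lemma \ref{l7}).

The regularity argument borrows from minimal surface theory. Tight sequences and
their replacements are modelled on the almost minimizing property of Pitts \cite{Pi},
see also \cite{CLS}. Proposition \ref{p1} is an analogue of the theorem of Schoen and
Simon \cite{SS}, and the use of De Giorgi's iteration on a tilt function is due to
Bellettini \cite{Be}. For classical stable solutions, nondegeneracy is proved in
\cite{KaW}, and curvature estimates for $N\leq6$ follow from \cite{CFFS,FS,LZ}. We
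claim no novelty for those cases. We need to allow singular sets and double points,
in any dimension, and so we give a full proof.

\section{Proof of Theorem \ref{t1}}

We begin with the compactness of stable solutions.

\begin{prop}\label{p1}
Let $u_k$ be stable solutions in $U$, with locally uniformly bounded gradients, and
let $u_k\to u$ locally uniformly. Then $u$ is a stable solution in $U$, one may take
$Z=\Sigma(u)$ in \eqref{stab}, and $\dim\Sigma(u)\leq N-7$.
\end{prop}

Three lemmas are needed. For $p\in\RR^N$, a unit vector $e$ and $\delta>0$, put
$$G_0(p)=|p|,\qquad G_e(p)=\big(|p|^2-(p\cdot e)^2+\delta(1-|p|^2)^2\big)^{1/2}.$$
Below, $G$ is either of these functions. It is locally Lipschitz, smooth where it is
positive, and $p\cdot\nabla G(p)=G(p)$ if $|p|=1$ and $G(p)>0$. The only zeros of
$G_e$ are $\pm e$.

\begin{lemma}\label{l1}
There exist $\delta,c_1>0$, depending only on $N$, such that every harmonic function
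$u$ satisfies $G(\nabla u)\,\Delta[G(\nabla u)]\geq c_1|D^2u|^2$ wherever
$G(\nabla u)>0$.
\end{lemma}

\begin{proof}
Fix a point and put $p=\nabla u$, $S=D^2u$. The matrix $S$ is symmetric and
trace-free. For $G_0$ the left-hand side is $|S|^2-|Sp|^2/|p|^2\geq|S|^2/N$.

For $G=G_e$, choose an orthonormal basis with $e_N=e$ and $p=re_1+p_Ne_N$. Put
$s=1-|p|^2$, so that $G^2=r^2+\delta s^2$, and $R=\sum_{1<i<N}|Se_i|^2$. Since
$\nabla s=-2Sp$ and $\Delta s=-2|S|^2$,
\begin{align*}
G\Delta G&=R+|Se_1|^2+4\delta|Sp|^2-2\delta s|S|^2-G^{-2}|rSe_1-2\delta sSp|^2\\
&=R+\delta G^{-2}|S(se_1+2rp)|^2-2\delta s|S|^2 .
\end{align*}
We have $|se_1+2rp|^2=s^2+4r^2$. Thus, for a unit vector $\xi$ in the plane spanned
by $e_1,e_N$,
$$G\Delta G=R+\delta\kappa|S\xi|^2-2\delta s|S|^2,\qquad
\kappa=4+\frac{(1-4\delta)s^2}{r^2+\delta s^2}.$$
Let $\delta\leq1/8$. Then $\kappa\geq\kappa_0:=4s_++1/5$. This is clear if
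$s\leq1/2$. If $1/2<s\leq1$, then $r^2<1/2<2s^2$ and $\kappa\geq4+4/17$.

Complete $\xi$ to an orthonormal basis $\xi,\xi'$ of the plane, and put
$a=\xi\cdot S\xi$, $b=\xi\cdot S\xi'$, $d=\xi'\cdot S\xi'$. The trace condition gives
$(a+d)^2\leq NR$, so $d^2\leq1.04\,a^2+26NR$. Therefore
$$|S|^2\leq|S\xi|^2+b^2+d^2+2R\leq2.04\,|S\xi|^2+(26N+2)R,$$
and $|S\xi|^2\geq0.49\,|S|^2-C_NR$. Since $s_+\leq1$ and $\kappa_0\leq5$, we obtain
$$G\Delta G\geq(1-5\delta C_N)R+\delta(0.098-0.04\,s_+)|S|^2\geq\frac{\delta}{20}|S|^2$$
as soon as $5\delta C_N\leq1$.
\end{proof}

We fix this $\delta$. In the next two lemmas $u$ is a stable solution in $B_1$ with
$|\nabla u|\leq L$, and all constants may depend on $N$ and $L$.

\begin{lemma}\label{l2}
{\rm(i)} The field $V(u)=(1-|\nabla u|^2)\nabla u$ satisfies
$\|V(u)\|_{H^1(B_{1/2})}\leq C$.\\
{\rm(ii)} For every $\tau>0$ there is $\sigma>0$ such that
$\int_PG(\nabla u)\,dx\leq\sigma$ implies $G(\nabla u)\leq\tau$ in $P\cap B_{1/2}$.
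\end{lemma}

\begin{proof}
Write $G$ for $G(\nabla u)$. Put $m=(1+|\nabla u|^2)/2$ and $f=G-km$, where
$0<k\leq k_*:=c_1/(2\max_{|p|\leq L}G(p))$. As $\Delta m=|D^2u|^2$, Lemma \ref{l1} gives
$$\Delta f\geq\frac{c_1}{2G}|D^2u|^2\quad\mbox{in }P\cap\{f>0\}.$$
On each sheet $|\nabla u|=1$, so $D^2u\,\nu=u_{\nu\nu}\nu$. Both $G(p)$ and
$(1+|p|^2)/2$ equal their radial derivatives on the unit sphere. Hence
$f_\nu=u_{\nu\nu}f$ on $\Gamma\cap\{f>0\}$.

For $\eta\in C_c^1(B_1\setminus Z)$, integration by parts now gives
$$\int_P|\nabla(f_+\eta)|^2+\int_\Gamma u_{\nu\nu}f_+^2\eta^2
=\int_Pf_+^2|\nabla\eta|^2-\int_P\eta^2f_+\Delta f .$$
The left-hand side is nonnegative by \eqref{stab}, applied to $C^1$ approximations of
the positive part. Thus
\begin{equation}\label{cacc}
\int_{P\cap\{f>0\}}\frac{f}{G}\,|D^2u|^2\eta^2\leq C\int_Pf_+^2|\nabla\eta|^2 .
\end{equation}
Since $f$ is bounded, cutting off $Z$ extends \eqref{cacc} to all
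$\eta\in C_c^1(B_1)$.

(i) Take $G=G_0$ and let $k\to0$. As $D^2u=0$ a.e.\ on $P\cap\{\nabla u=0\}$, we get
$\int_{P\cap B_{1/2}}|D^2u|^2\leq C$. The bounded field $V(u)$ vanishes on $\Gamma$
and outside $P$. So it is locally Lipschitz off $Z$, with gradient bounded by
$C|D^2u|\one_P$. Cutting off $Z$ gives (i).

(ii) Put $h=G/m$, so that $h\leq C$ and $|\nabla h|\leq C|D^2u|$. Let
$\zeta=(h-l)_+\eta$, with $l>0$ and $0\leq\eta\in C_c^1(B_1\setminus Z)$. Identity
\eqref{lap}, applied sheet by sheet, gives $\int_\Gamma\zeta\leq L\int_P|\nabla\zeta|$.
So the total variation of $\zeta\one_P$ is at most $(1+L)\int_P|\nabla\zeta|$, and
\begin{equation}\label{sob}
\|\zeta\|_{L^{N/(N-1)}(P)}\leq C\int_P|\nabla\zeta| .
\end{equation}
Again this extends to $0\leq\eta\in C_c^1(B_1)$.

Fix $t\in(0,k_*]$ with $t(1+L^2)\leq2\tau$, and set
$$k_j=t(1-2^{-j-1}),\qquad r_j=\tfrac12(1+2^{-j}),\qquad
Y_j=|P\cap B_{r_j}\cap\{h>k_j\}| .$$
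Take $l=(k_j+k_{j+1})/2$ and $\eta\in C_c^1(B_{r_j})$ with $0\leq\eta\leq1$,
$\eta=1$ on $B_{r_{j+1}}$ and $|\nabla\eta|\leq C2^j$. Use \eqref{cacc} with $k=k_j$.
On $\{h>l\}$ we have $f/G=(h-k_j)/h\geq t2^{-j}/C$. Hence
$$\int_{P\cap\{h>l\}}|\nabla h|^2\eta^2\leq C_t8^jY_j,$$
and the Cauchy--Schwarz inequality gives $\int_P|\nabla\zeta|\leq C_t4^jY_j$. On the
set defining $Y_{j+1}$ we have $\zeta\geq t2^{-j-3}$. So \eqref{sob} yields
$$Y_{j+1}\leq(C_t8^jY_j)^{N/(N-1)} .$$
Also $Y_0\leq4\sigma/t$. For small $\sigma$ it follows that $Y_j\to0$. Then $h\leq t$,
and so $G\leq\tau$, in $P\cap B_{1/2}$.
\end{proof}

\begin{lemma}\label{l3}
There exist $c_2,\sigma_0>0$ with the following properties.\\
{\rm(i)} If $0\in\partial P$, then $\sup_{B_1}u\geq c_2$.\\
{\rm(ii)} If $\int_PG_e(\nabla u)\,dx\leq\sigma_0$, then in $B_{1/4}$ the function $u$
is the sum of two classical solutions with disjoint positivity sets, both obeying the
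bounds in {\rm(R3)}.
\end{lemma}

\begin{proof}
(i) If $\sup u$ is small, so is $\int_{B_{1/2}}|\nabla u|^2$, by \eqref{en}. Lemma
\ref{l2}(ii) for $G_0$, rescaled, gives $|\nabla u|\leq1/2$ in $P\cap B_{1/4}$. So
$\Gamma$ does not meet $B_{1/4}$, and $u$ is harmonic there by \eqref{lap}. By the
minimum principle $0\notin\partial P$.

(ii) By Lemma \ref{l2}(ii), $P\cap B_{1/2}$ is the union of the two disjoint open sets
$P^\pm$ on which $|\nabla u\mp e|<\tau_0$. Each is a union of components of
$P\cap B_{1/2}$, so $u\one_{P^\pm}$ are solutions in $B_{1/2}$. They have no double
points, because the two gradients at a double point are opposite. By \eqref{lap} they
satisfy the hypotheses of (R3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
We may assume that $U$ is connected and $|\nabla u_k|\leq L$. Let $\mathcal L$ be the
class of functions, defined on domains, which are uniform limits on each relatively
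compact subdomain of stable solutions with gradient bounded by $L$. This class is
invariant under rigid motions and the rescalings $u(r\,\cdot)/r$, and closed under
locally uniform limits. We prove the conclusion for all $u\in\mathcal L$.

{\it Step 1: properties of the limit.} Clearly $u$ is harmonic in $P$. By \eqref{en},
$u_k\to u$ strongly in $H^1_{\rm loc}$. Along a subsequence,
$\one_{\{u_k>0\}}$ converges weakly-$*$ to some $\chi$. Then $\chi=1$ on $P$ and
\eqref{stat} holds. By the observation after \eqref{stat},
\begin{equation}\label{chi}
\chi=\one_P\quad\mbox{if $u$ is a solution and }u\not\equiv0 .
\end{equation}
Lemma \ref{l2}(i) gives $V(u)\in H^1_{\rm loc}$. Every $x\in U\cap\partial P$ is a limit
of free boundary points of $u_k$, since otherwise $u$ would be harmonic near $x$. So
Lemma \ref{l3}(i) gives
\begin{equation}\label{nd}
\sup_{B_r(x)}u\geq c_2r\quad\mbox{if }x\in\partial P,\ B_r(x)\Subset U .
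\end{equation}
By (R4), the blow-ups of $u$ at such points are nonzero $1$-homogeneous elements of
$\mathcal L$.

{\it Step 2: regular points.} Call $(e\cdot x)_+$ and $|e\cdot x|$ the {\it models}.
If $u$ is a model in $B_2$, then strong convergence and \eqref{chi} give
$\int_{B_1\cap\{u_k>0\}}G_e(\nabla u_k)\to0$. Hence there is $\sigma_1(N,L)>0$ such
that Lemma \ref{l3}(ii) applies to every stable solution with gradient bounded by $L$
whose distance to a model in $L^\infty(B_2)$ is less than $\sigma_1$.

Consequently, if $u\in\mathcal L$ is defined near $\overline B_2$ and is that close to
a model, then the sheets of $u_k$ and the corresponding harmonic functions converge
smoothly in $B_{1/8}$ along a subsequence, and $u$ is regular in $B_{1/8}$. It follows
that a free boundary point of $u\in\mathcal L$ is regular exactly when some blow-up at
it is a model, and that the convergence near such a point is smooth, sheet by sheet.

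It also follows that the singular set is upper semicontinuous. Indeed, let $v_j\to v$
in $\mathcal L$, $x_j\in\Sigma(v_j)$ and $x_j\to x$. By \eqref{nd}, $x$ is a free
boundary point of $v$. If it were regular, a fixed rescaling of $v_j$ about $x$ would
be close to a model for large $j$, and $x_j$ would be regular. So $x\in\Sigma(v)$.

{\it Step 3: stability.} Suppose that $\Sigma(u)$ is polar and $u\not\equiv0$. Then $u$
is a solution. Near an interior point of $\{u=0\}$, the functions $u_k$ have no free
boundary for large $k$, by Lemma \ref{l3}(i), and so they vanish, by \eqref{chi}. Near
all other regular points the convergence is smooth, sheet by sheet. A function $\Psi$
as in \eqref{stab}, supported away from $\Sigma(u)$, is therefore admissible for $u_k$
when $k$ is large, after cutting off the exceptional set of $u_k$. Passing to the limit
gives \eqref{stab} for $u$ with $Z=\Sigma(u)$.

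{\it Step 4: dimension reduction.} Suppose that $\Sigma(u)\neq\emptyset$. Steps 1 and 2
provide the hypotheses of Federer's reduction \cite[Appendix A]{Si}. It gives an integer
$1\leq d\leq N$ with $\dim\Sigma(u)\leq N-d$, and a $1$-homogeneous $w\in\mathcal L$ on
$\RR^N$ which depends only on $x_1,\dots,x_d$ and has
$\Sigma(w)=\{0\}\times\RR^{N-d}$. We show that $d\leq6$ forces $w$ to be a model, which
is impossible. With Step 3, this will finish the proof.

Let $d=1$, so that $w=\alpha(x_1)_++\beta(-x_1)_+$ with, say, $\alpha>0$. Since
$V(w)\in H^1_{\rm loc}$, we have $\alpha(1-\alpha^2)=-\beta(1-\beta^2)$. If $\beta=0$,
then $\alpha=1$. If $\beta>0$, then $\chi=1$ and \eqref{stat} gives $\alpha=\beta$. Hence
$\alpha=\beta=1$.

Let $2\leq d\leq6$. By Step 3, $w$ is stable. Using slowly varying cut-off functions in
the last $N-d$ variables, we see that $w$, as a function on $\RR^d$, satisfies
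\eqref{stab} in $\RR^d\setminus\{0\}$. If it has no double point, it is a model by (R5).

Otherwise, consider the components $W$ of $\{w>0\}\subset\RR^d$. In $W$ the function
$|\nabla w|^2$ is subharmonic and $0$-homogeneous, and it equals $1$ on the nonempty set
$\partial W\setminus\{0\}$. By the maximum principle and Hopf's lemma there are two
cases. Either $w_{\nu\nu}<0$ on all sheets bounding $W$, or $|\nabla w|\equiv1$ in $W$.
In the second case $w$ is linear in $W$ and $W$ is a half-space. By \eqref{dbl}, the
second case occurs on both sides of a double point. So $w=|e\cdot x|$.
\end{proof}

We turn to the min-max argument, and write $\|\cdot\|$ for the norm of $L^2(\Omega)$.
We truncate at $\uu$ by setting
$$X=\{w\in E;\ \uu\leq w\leq M\},\qquad Tw=\min\{\max\{w,\uu\},M\}.$$
For $w\in E$ we have $J(\max\{w,\uu\})+J(\min\{w,\uu\})=J(w)+J(\uu)$, while
$J(\min\{w,\uu\})\geq J(\uu)$ by the choice of $\uu$. Hence, for $w\in g+H_0^1(\Omega)$,
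\begin{equation}\label{T}
Tw\in X,\qquad J(Tw)\leq J(w),\qquad|Tw-b|\leq|w-b|\ \mbox{ for all }b\in X .
\end{equation}
From now on $X$ carries the $L^2$ distance. Then $J$ is lower semicontinuous and the
sets $X_s=\{w\in X;\ J(w)\leq s\}$ are compact. As $D$ is convex, on the segment joining
$v,w\in X$ we have
\begin{align}
J&\leq\max\{J(v),\,D(w)+|\{v>0\}|\}&&\mbox{if }w\leq v,\label{seg1}\\
J&\leq\max\{J(v),J(w)\}+|U|&&\mbox{if }w=v\mbox{ outside }U.\label{seg2}
\end{align}

\begin{lemma}\label{l4}
For every $\eta>0$ there is $\rho>0$ such that any $v,w\in X_c$ with $\|v-w\|\leq\rho$
are joined by a polygonal path, made of functions lying pointwise between $v$ and $w$,
on which $J\leq\max\{J(v),J(w)\}+\eta$.
\end{lemma}

\begin{proof}
By smoothing a fine cubical grid, choose a Lipschitz partition of unity
$\phi_1,\dots,\phi_n$ on $\Omega$ such that each set $\{\phi_i>0\}$, and also
$\bigcup_i\{0<\phi_i<1\}$, has measure at most $\eta/3$. Put
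$$d_i=\int_\Omega\phi_i\big(|\nabla w|^2+\one_{\{w>0\}}-|\nabla v|^2-\one_{\{v>0\}}\big)dx$$
and relabel so that $d_1\leq\dots\leq d_n$. Let
$\theta=\phi_1+\dots+\phi_{j-1}+t\phi_j$, with $1\leq j\leq n$ and $0\leq t\leq1$. The
functions $z=(1-\theta)v+\theta w$ form a polygonal path from $v$ to $w$. We have
$\nabla z=(1-\theta)\nabla v+\theta\nabla w+(w-v)\nabla\theta$ and
$|\{0<\theta<1\}|\leq2\eta/3$. So, for $\rho\leq1$,
$$J(z)\leq J(v)+(d_1+\dots+d_{j-1}+td_j)+2\eta/3+C\rho,$$
where $C$ depends only on $c$ and the partition. The bracket is a convex function of
$j-1+t$, so it is at most $\max\{0,J(w)-J(v)\}$. It remains to take $C\rho\leq\eta/3$.
\end{proof}

For open $U\subset\Omega$, write $v\sim_Uw$ if, for some $s<c$, both functions lie in a
connected subset of $X_s$ whose elements all coincide outside $U$. This is an
equivalence relation on $\{w\in X;\ J(w)<c\}$. For $U=\Omega$ we write $\sim$.

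Two points of a connected metric space are joined by finite chains with arbitrarily small
steps. So Lemma \ref{l4} and the definition of $c$ give $w_0\not\sim w_1$. Lemma
\ref{l4} also shows that
\begin{equation}\label{near}
v_k\to v\mbox{ in }X,\quad\limsup J(v_k)<c\quad\Longrightarrow\quad
v_k\sim v\mbox{ for large }k .
\end{equation}

Let $b_k\in X$ and $J(b_k)<c$. We call the sequence $(b_k)$ {\it tight in} $U$ if
$J(v_k)\to c$ for every choice of $v_k\sim_Ub_k$. In that case every such sequence
$(v_k)$, and each of its subsequences, is tight in $U$ as well.

\begin{lemma}\label{l5}
Let $J(b_k)<c$ and $b_k\to u$ in $X$, and suppose that $(b_k)$ is not tight in $U$. Then
there exist $b\in X$, with $J(b)<c$ and $b\sim b_k$ for infinitely many $k$, and a
connected set $K\subset X_c$ which contains $u$ and $b$ and whose elements equal $u$
outside $U$.
\end{lemma}

\begin{proof}
Along a subsequence there are $v_k\sim_Ub_k$ with $\sup_kJ(v_k)<c$. Let $K_k$ be the
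closures of the connected sets which join them. As $X_c$ is compact, we may assume that
$v_k\to b$ and that $K_k\to K$ in the Hausdorff distance. Then $K$ is connected, and
$b\sim v_k\sim b_k$ for large $k$ by \eqref{near}.
\end{proof}

To handle tight sequences we replace their terms by local minimizers.

\begin{lemma}\label{l6}
Let $b\in X$ with $J(b)<c$, let $U\subset\Omega$ be open and let $\epsilon\in\{0,1\}$.
There is $v\sim_Ub$ with $J(v)+\epsilon\|v-b\|^2\leq J(b)$ which is locally Lipschitz in
$U$ and satisfies, in $U\cap\{v>0\}$, the equation $\Delta v=\epsilon(v-b)$ and the bound
\begin{equation}\label{lip}
|\nabla v(x)|\leq C\Big(1+\frac{v(x)}{\dist(x,\partial U)}\Big),\qquad C=C(N,M,\Omega).
\end{equation}
If $\epsilon=0$, then $v$ is a stable solution in $U$.
\end{lemma}

\begin{proof}
Fix $s\in(J(b),c)$ and put $Y=\{w\in X;\ w=b\mbox{ outside }U\}$. Let $K$ be the
component of $b$ in the compact set $Y\cap X_s$, and let $v$ minimize
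$\Phi(w)=J(w)+\epsilon\|w-b\|^2$ on $K$. Then $v\sim_Ub$ and $\Phi(v)\leq J(b)$.

Suppose that $w\in Y$ is close to $v$ and $\Phi(w)<\Phi(v)$. Then
$J(v),J(w)\leq J(b)<s$, so $w\in K$ by Lemma \ref{l4}, a contradiction. Thus $v$ is a
local minimizer of $\Phi$ in $Y$. By \eqref{T}, $\Phi(v)\leq\Phi(Tw)\leq\Phi(w)$ for
every perturbation $w$ of $v$ in $U$ with $\|Tw-v\|$ small. As $|Tw-v|\leq M$, this
includes all perturbations supported in a ball $B\Subset U$ of small radius $r$. For
$\epsilon=0$, (R1) shows that $v$ is a stable solution.

In general, for nonnegative $w\in v+H_0^1(B)$, Poincar\'e's inequality gives
$$J_B(v)-J_B(w)\leq2M\int_B|w-v|\leq Cr\int_B(|\nabla v|+|\nabla w|)
\leq Cr\,(J_B(v)+J_B(w)).$$
By (R2) and (R1), $v$ is locally Lipschitz and
\begin{equation}\label{slope}
\limsup_{z\to y}\frac{v(z)}{|z-y|}\leq C_N\quad\mbox{at every zero }y\in U\mbox{ of }v .
\end{equation}
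Variations inside $U\cap\{v>0\}$ give the equation, so $|\Delta v|\leq M$ there.

Let $x\in U$, $v(x)>0$, and let $B_d(x)$ be the largest ball about $x$ in
$U\cap\{v>0\}$. Harnack's inequality and the interior gradient estimate give
$|\nabla v(x)|\leq C(v(x)/d+Md)$. This proves \eqref{lip} if $d=\dist(x,\partial U)$.
Otherwise $\partial B_d(x)$ contains a zero $y\in U$. Let $h\geq0$ be the harmonic
function in $B_d(x)$ with the boundary values of $v$. For $z$ on the radius from $x$ to
$y$ we have $|v(z)-h(z)|\leq Md|z-y|$ and, by Harnack's inequality,
$h(z)\geq2^{1-N}h(x)|z-y|/d$. Now \eqref{slope} gives $v(x)\leq Cd$, and \eqref{lip}
follows again.
\end{proof}

\begin{prop}\label{p2}
Let $(b_k)$ be tight in $U$ and $b_k\to u$ in $X$.\\
{\rm(i)} In $U$, the function $u$ is locally Lipschitz, and where it is positive it is
harmonic and satisfies \eqref{lip}.\\
{\rm(ii)} The function $u$ is a stable solution in $U$, with $Z=\Sigma(u)$.\\
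{\rm(iii)} We have $b_k\to u$ in $H^1_{\rm loc}(U)$. If $\chi$ is a weak-$*$ limit point
of $\one_{\{b_k>0\}}$, then $\chi-\one_{\{u>0\}}$ is locally constant in $U$.
\end{prop}

\begin{proof}
(i) Apply Lemma \ref{l6} to $b_k$ with $\epsilon=1$, obtaining $v_k$. By tightness,
$\|v_k-b_k\|^2\leq J(b_k)-J(v_k)\to0$. So $v_k\to u$, locally uniformly in $U$ by
\eqref{lip}. On compact subsets of $U\cap\{u>0\}$, $\Delta v_k$ is bounded and tends to
$0$ in $L^2$, so the convergence there is in $C^1$. This gives (i).

(ii) Let $U'\Subset U$ be open. Apply Lemma \ref{l6} in $U'$ with $\epsilon=0$, obtaining
new functions $v_k$. Along a subsequence $v_k\to v$ in $X$, and by Proposition \ref{p1}
$v$ is a stable solution in $U'$ with $Z=\Sigma(v)$. It suffices to show that $v=u$.

The sequence $(v_k)$ is tight in $U$. So by (i), both $u$ and $v$ are continuous in $U$
and harmonic where positive. They agree in $U\setminus\overline{U'}$. Let $W$ be a
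component of $U\cap\{u>0\}$. By the maximum principle, $W$ meets
$U\setminus\overline{U'}$. Thus the set of points of $W$ near which $u=v$ is open and
nonempty. At a limit point of this set in $W$ both functions are positive, hence analytic
nearby, so the set is also closed in $W$. Therefore $u=v$ on $\{u>0\}$. By symmetry $u=v$
on $\{v>0\}$.

(iii) For $\zeta\in C_c^\infty(U)$ and $\xi\in C_c^\infty(U,\RR^N)$, consider the curves
$t\mapsto(1+t\zeta)b_k$ and $t\mapsto b_k\circ({\rm id}+t\xi)^{-1}$. They are continuous
in $L^2$, and along each of them $J=J(b_k)+t\ell_k+O(t^2)$, uniformly in $k$. We claim
that $\ell_k\to0$. Otherwise, along a subsequence, moving $t$ in the suitable direction
lowers $J$ by a fixed amount without ever exceeding $J(b_k)$. After composing with $T$,
this contradicts tightness.

For the first curve, $\ell_k\to0$ and \eqref{en} give
$$\lim\int|\nabla b_k|^2\zeta=-\lim\int b_k\nabla b_k\cdot\nabla\zeta
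=-\int u\nabla u\cdot\nabla\zeta=\int|\nabla u|^2\zeta,$$
which is the strong convergence. For the second curve, $\ell_k\to0$ then gives
\eqref{stat} with $\chi$. By (ii), \eqref{stat} also holds with $\one_{\{u>0\}}$, and the
last assertion follows.
\end{proof}

The next lemma makes up for the discontinuity of $J$. It strengthens \eqref{near}.

\begin{lemma}\label{l7}
If $b_k\to u$ in $X$, $J(b_k)<c$ and $J(u)<c$, then $b_k\sim u$ for large $k$.
\end{lemma}

\begin{proof}
Suppose, passing to a subsequence, that $b_k\not\sim u$ for all $k$. For Lipschitz
$\zeta$ with $0\leq\zeta\leq1$ and $w\in X$, put $w^\zeta=\uu+\zeta(w-\uu)$. Thanks to the
truncation, $w^\zeta\in X$ and $w^\zeta\leq w$.

We first show that $(b_k)$ is tight in a ball about any given $x\in\Omega$. A point is
polar and $u-\uu$ is bounded. So there are balls $U\Subset U'\Subset\Omega$ about $x$ and
a function $\zeta$, equal to $0$ on $U$ and to $1$ outside $U'$, such that
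$$D(u^\zeta)+|\{u>0\}|+|U'|<c .$$
Let $b\in X$ satisfy $J(b)<c$ and $b=u$ outside $U$. Then $b^\zeta=u^\zeta$, and
\eqref{seg1} gives $b\sim u^\zeta\sim u$. By Lemma \ref{l5}, $(b_k)$ must be tight in $U$.

By Proposition \ref{p2}(iii), $b_k\to u$ in $H^1_{\rm loc}(\Omega)$, and
$\chi-\one_{\{u>0\}}$ is constant for each limit point $\chi$. The constant is $0$,
because $\chi=1$ on $\{u>0\}$, a set of positive measure by (H1). So
$|\{b_k>0\}|\to|\{u>0\}|$.

Since $u-\uu\in H^1_0(\Omega)$, Hardy's inequality provides a new $\zeta$, with compact
support in $\Omega$, such that $D(u^\zeta)+|\{u>0\}|<c$. Now $b_k^\zeta\to u^\zeta$ in
$H^1(\Omega)$, and therefore
$$D(b_k^\zeta)+|\{b_k>0\}|\to D(u^\zeta)+|\{u>0\}|<c .$$
By \eqref{seg1} and \eqref{near}, $b_k\sim b_k^\zeta\sim u^\zeta\sim u$ for large $k$.
This is a contradiction.
\end{proof}

\medskip
\noindent{\sc End of the proof of Theorem \ref{t1}.}
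By \eqref{T}, for each $s>c$ the component of $w_0$ in $X_s$ contains $w_1$. These
components are compact and nested. Their intersection is a connected set
$\mathcal C\subset X_c$ containing $w_0$ and $w_1$. Put
$$\mathcal A=\{w\in X;\ w\sim w_0\},\qquad
\mathcal B=\{w\in X;\ J(w)<c\}\setminus\mathcal A,$$
so that $w_0\in\mathcal A$ and $w_1\in\mathcal B$.

If some $u\in\mathcal C$ lies outside $\overline{\mathcal A}\cup\overline{\mathcal B}$,
then $J(u)=c$ and $u$ is a local minimizer in $X$. As in Lemma \ref{l6}, it satisfies both
(a) and (b). Proposition \ref{p1}, applied to a constant sequence, bounds
$\dim\Sigma(u)$, and we are done.

Otherwise, as $\mathcal C$ is connected, there is
$u\in\overline{\mathcal A}\cap\overline{\mathcal B}$. Choose $a_k\in\mathcal A$ and
$b_k\in\mathcal B$ converging to $u$. Lemma \ref{l7} shows that $J(u)=c$. Assume that (a)
fails, so that $u$ does not minimize near some point of $\Omega$, which we take as the
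origin. We shall prove (b).

We claim that, for every small $R>0$, one of the two sequences is tight in
$\Omega\setminus\overline B_R$. If not, two applications of Lemma \ref{l5} give
$a\in\mathcal A$, $b\in\mathcal B$ and a connected set $K\subset X_c$ containing $a$, $u$
and $b$, whose elements equal $u$ in $B_R$. Choose $r<R$ with
$\max\{J(a),J(b)\}+|B_r|<c$. By \eqref{T} there is $w\in X$, equal to $u$ outside $B_r$,
with $J(w)<c$. Put $\psi=w-u$. For all $v\in K$ we have $v+\psi\in X$ and
$$J(v+\psi)=J(v)+J(w)-c\leq J(w)<c .$$
So $a+\psi\sim b+\psi$. By \eqref{seg2}, $a\sim a+\psi$ and $b\sim b+\psi$. Hence
$a\sim b$, which is false. This proves the claim.

We apply Proposition \ref{p2} and let $R\to0$. Then $u$ is a stable solution in
$\Omega\setminus\{0\}$, and
\begin{equation}\label{lip0}
|\nabla u(x)|\leq C(1+u(x)/|x|)\quad\mbox{for small }x\neq0\mbox{ with }u(x)>0 .
\end{equation}
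If $u>0$ in a punctured neighbourhood of $0$, then $u$, being bounded, extends to a
positive harmonic function near $0$. Otherwise $u$ has zeros on spheres
$\partial B_{r_j}$ with $r_j\downarrow0$. Integrating \eqref{lip0} along great circles
gives $u\leq Cr_j$ on $\partial B_{r_j}$. So $|\nabla u|\leq C$ near these spheres, with
$C$ independent of $j$. The function $(|\nabla u|^2-1)_+$, extended by $0$ outside $P$, is
locally bounded in $\Omega\setminus\{0\}$, and it is continuous and subharmonic at regular
points. By the maximum principle it is bounded in $B_{r_1}\setminus B_{r_j}$, uniformly in
$j$. Thus $u$ is Lipschitz near $0$ and $u(0)=0$. In both cases we may add the origin to
$Z$, and (b) holds.

Under either (a) or (b), $u$ is a stable solution near each point of $\Omega$. So
$\dim\Sigma(u)\leq N-7$ by Proposition \ref{p1}.

Finally, let $U_1,U_2\subset\Omega$ be open and disjoint, and suppose that $u$ is stable in
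neither. By Proposition \ref{p2}, $(a_k)$ is not tight in $U_1$ and $(b_k)$ is not tight in
$U_2$. Let $a\in\mathcal A$, $K_1$ and $b\in\mathcal B$, $K_2$ be given by Lemma \ref{l5}.
Since $J(u)=c$, the connected sets $K_2+a-u$ and $K_1+b-u$ lie in $X_{J(a)}$ and
$X_{J(b)}$, respectively. Hence $a\sim a+b-u\sim b$, a contradiction. \qed

\section{Proof of Theorem \ref{t2}}

Let $K\subset\Omega$ range over the closures of nonempty smooth open sets compactly
contained in $\Omega$. Let $v_K$ be the function which is harmonic in $\Omega\setminus K$,
equal to $0$ on $K$ and to $1$ on $\partial\Omega$. Define
$$\lambda^\star=\inf_K\,\max_{\partial K}|\nabla v_K|,$$
the gradient being taken from outside $K$. If $y$ maximizes $x_1$ on $K$, then
$v_K\geq(x_1-y_1)/\diam\Omega$, with equality at $y$. Hence
$1/\diam\Omega\leq\lambda^\star<\infty$.

\begin{lemma}\label{l8}
Let $u$ be a nontrivial solution of \eqref{IB}. Then $\lambda\geq\lambda^\star$. If
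$\partial\Omega$ has nonnegative mean curvature, then $u$ has no double points.
\end{lemma}

\begin{proof}
Near $\partial\Omega$ the function $u$ is positive, and smooth up to the boundary. The set
$\Gamma$ is nonempty, since otherwise $u$ would be harmonic by \eqref{lap}. Let $\Sigma$ be
the singular set, and let $f=(|\nabla u|^2-\lambda^2)_+$ in $P$ and $f=0$ elsewhere. Then
$f$ is bounded, it is continuous and subharmonic in $\Omega\setminus\Sigma$, and it
vanishes on $\Gamma$. The maximum principle in $P$ gives $f\leq Cu$.

For a regular value $t\in(0,1)$ of $u$, take $K=\{u\leq t\}$. Then $v_K=(u-t)_+/(1-t)$, so
$\lambda^\star\leq(\lambda^2+Ct)^{1/2}/(1-t)$. By Sard's theorem we may let $t\to0$, and so
$\lambda^\star\leq\lambda$.

Let $n$ be the outer normal of $\partial\Omega$, and suppose that the sum $H$ of the
principal curvatures is nonnegative. On $\partial\Omega$ we have
$\partial_n|\nabla u|^2=-2H|\nabla u|^2\leq0$. If $f\not\equiv0$, then $f$ is nonconstant
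and attains its positive maximum on $\partial\Omega$, which contradicts Hopf's lemma. So
$|\nabla u|\leq\lambda$.

By the maximum principle, each component of $P$ is adjacent to a whole component of
$\partial\Omega$. A nonconstant affine function cannot equal $1$ on a closed hypersurface,
so $|\nabla u|\not\equiv\lambda$ in each component of $P$. Hence $|\nabla u|<\lambda$ in
$P$, and Hopf's lemma gives $u_{\nu\nu}<0$ on every sheet. By \eqref{dbl} there are no
double points.
\end{proof}

Fix $\lambda>\lambda^\star$, and let $g$ be the constant $1/\lambda$. Choose $K$ such that
$v=v_K/\lambda$ satisfies $|\nabla v|\leq\mu<1$ on $\partial K$. Let $w_0$ minimize $J$ on
$\{w\in E;\ w\leq v\}$, and let $w_1=g$. The following lemma adapts the small measure
argument of \cite{MR}.

\begin{lemma}\label{l9}
There exist $\rho\in(0,\|g-v\|)$ and $a>0$ such that, for $w\in E$,\\
{\rm(i)} $J(w)\geq J(g)+a\|w-g\|^2$ if $\|w-g\|\leq\rho$;\\
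{\rm(ii)} $J(w)\geq J(w_0)+a\|(w-v)_+\|^2$ if $\|(w-v)_+\|\leq\rho$.
\end{lemma}

\begin{proof}
Fix $q>2$ such that $H_0^1(\Omega)$ embeds in $L^q(\Omega)$.

(i) Let $m=|\{w=0\}|$. Then $m\leq\lambda^2\rho^2$, and $m^{2/q}\leq CD(w)$ by Sobolev's
inequality. For small $\rho$,
$$J(w)-J(g)=D(w)-m\geq(1-Cm^{1-2/q})D(w)\geq D(w)/2 .$$
Poincar\'e's inequality gives (i).

(ii) Let $z=(w-v)_+$, $m=|K\cap\{z>0\}|$ and $S=D(z)+m$. We may assume $z\neq0$. Since
$J(\min\{w,v\})\geq J(w_0)$ and $\max\{w,v\}=v+z$,
$$J(w)-J(w_0)\geq J(v+z)-J(v)\geq S+2\int_\Omega\nabla v\cdot\nabla z
\geq S-2\mu\int_{\partial K}z .$$
Extend the outer normal of $K$ to a smooth field of length at most $1$. The divergence
theorem gives
$$2\int_{\partial K}z\leq2\int_K|\nabla z|+C\int_Kz\leq S+C\int_Kz .$$
By the inequalities of H\"older and Sobolev, $\int_Kz\leq m^{1/2}\rho$ and
$\int_Kz\leq Cm^{1-1/q}D(z)^{1/2}$. Hence
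$$\frac1S\int_Kz\leq\min\{\rho S^{-1/2},\,CS^{1/2-1/q}\},$$
which tends to $0$ as $\rho\to0$, uniformly in $S$. For small $\rho$ we get
$J(w)-J(w_0)\geq(1-\mu)S/2$, and Poincar\'e's inequality gives (ii).
\end{proof}

\medskip
\noindent{\sc End of the proof of Theorem \ref{t2}.}
Since $\|(w-v)_+\|\leq\|w-w_0\|$, Lemma \ref{l9}(ii) shows that $w_0$ is a local minimizer
of $J$ in $E$ for the $L^2$ distance. Competitors may be truncated at $g$, so $w_0$
minimizes in $B\cap\Omega$ for all small balls $B$. By (R1) and Proposition \ref{p1}, it is
a solution with $\dim\Sigma(w_0)\leq N-7$. If $h$ is its harmonic replacement in
$B\cap\Omega$, then $\int_{B\cap\Omega}|\nabla(w_0-h)|^2\leq|B|$. By Morrey's standard
iteration, $w_0$ is H\"older continuous on $\overline\Omega$. It vanishes on $K$, so
$u_1=\lambda w_0$ is a nontrivial solution of \eqref{IB}.

We have $\rho<\|g-v\|\leq\|g-w_0\|$. So every path from $w_0$ to $g$ meets both
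$\{\|(w-v)_+\|=\rho\}$ and $\{\|w-g\|=\rho\}$. By Lemma \ref{l9},
$$c\geq\max\{J(w_0),J(g)\}+a\rho^2 .$$
Thus Theorem \ref{t1} applies, with $\uu=w_0$ and $M=g$. It gives a solution $u$ with
$w_0\leq u\leq g$, $J(u)=c$ and $\dim\Sigma(u)\leq N-7$. The inequalities $w_0\leq u\leq g$
show that $u$ is continuous up to $\partial\Omega$, and the value of $J(u)$ shows that
$u\neq w_0$ and $u\neq g$. So $u_2=\lambda u$ is a second nontrivial solution, and
$u_1\leq u_2$. The remaining assertions follow from Lemma \ref{l8}. \qed

\end{document}
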